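\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\U}{\mathscr U}
\newcommand{\Lim}{\mathscr L}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Integral points on spherical homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the asymptotic formula of the logarithmic Manin conjecture for the integral points of bounded log anticanonical height on a split spherical homogeneous space over $\Q$ with connected generic Borel stabilizers. The isotropy group need not be reductive, and its arithmetic quotient may have infinite volume. The same formula is obtained for partial compactifications whose deepest boundary strata are parabolically induced.
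\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety over $\Q$, let $D$ be a strict normal crossings divisor, and set $U=X\smallsetminus D$. The {\em logarithmic Manin conjecture} concerns the integral points of $U$ whose height with respect to $-K_X-D$ is at most $T$. Under suitable positivity assumptions, and after removing accumulating subsets, their number should be asymptotic to $cT(\log T)^{b-1}$. Here $b$ is the Picard number of $U$ plus the number of components of $D$ through a deepest real stratum. The framework is due to A.~Chambert-Loir and Y.~Tschinkel \cite{CT10,CT12}. F.~Wilsch \cite{Wi24} discovered that certain strata are {\em obstructed} and must be discarded, and T.~Santens \cite{San23} formulated a general conjecture that takes this into account.

The conjecture is known for partial compactifications of vector groups \cite{CT12}, of split adjoint groups \cite{TT13} and of tori \cite{San23}. The last two families consist of {\em spherical varieties}. For rational points, i.e.\ for $D=\varnothing$, various spherical varieties have been treated, for example in \cite{FMT89,BT98,BBDG24}; see also the recent preprint \cite{Pr26}.

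Integral points of a homogeneous space are usually counted by translating a closed orbit of the isotropy group in an arithmetic quotient. This method goes back to \cite{DRS93,EM93} and was developed in \cite{EMS96,GOS09,KSS18,Zh24}, mostly for orbits of finite volume. Orbits of infinite volume are harder and produce additional logarithms, as H.~Oh and N.~Shah showed for the split hyperboloid \cite{OS14}.

We prove the asymptotic formula for every split spherical homogeneous space with connected generic Borel stabilizers and without non-constant invertible functions (Theorem~\ref{thm:homogeneous}). There is no further condition on the isotropy group, and $b$ turns out to be the number of colors. This is a case of Theorem~\ref{thm:main}, which allows any invariant boundary $D$ whose deepest unobstructed strata are parabolically induced. Other boundaries, other heights and disconnected Borel stabilizers are not treated here.

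The proof makes no use of the orbits of the isotropy group. The average of the counting measure over a unipotent group is an Euler product with one pole for each Borel stable prime divisor of $U$. Local integrals of this kind occur in \cite{Sak13}, and we analyze the product much as in the toric case \cite{BT98}. The average bounds the rescaled counting measures, so their limits form a compact set. By parabolic induction these limits become measures on an arithmetic quotient that are invariant under a horospherical subgroup, and rescaling the height becomes a diagonal flow. Mixing then leaves only one possible limit. Expanding horospheres have been used for counting since the thesis of G.~Margulis, and their combination with a mean value formula appears in \cite{Ve98}.

Section~\ref{s:statement} contains the statements, and Section~\ref{s:reduction} reduces them to an equidistribution theorem near a single stratum. The unipotent averages are computed in Section~\ref{s:averages}, and the limits are determined in Section~\ref{s:limits}.

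\section{Integral points on spherical varieties}\label{s:statement}

\subsection{Notations}\label{s:notations}
Let $G$ be a split connected reductive group over $\Q$ with a Borel subgroup $B$. Let $X$ be a smooth projective geometrically integral variety over $\Q$ of positive dimension, with a faithful action of $G$. We assume that $X$ is spherical, and denote by $X_0\subseteq X^\circ$ the open orbits of $B$ and of $G$. The irreducible components $D_j$ ($j\in\mathscr D$) of $X\smallsetminus X_0$ are divisors, and those that are not $G$-stable are the {\em colors}. We also assume that $X$ is {\em toroidal}, that is, the union $\Delta$ of the colors contains no $G$-orbit.

\begin{definition}
The variety $X$ is {\em split} if all the $D_j$ are geometrically irreducible and the stabilizers in $B$ of the points of $X_0$ are connected.
\end{definition}

From now on $X$ is split. Let $P$ be the stabilizer of $X_0$ and $N$ its unipotent radical. We use the local structure theorem (\cite{BLV86}, \cite[\S29]{Ti11}, and \cite{KK16} for non-closed fields). It gives an isomorphism $X\smallsetminus\Delta\cong N\times Z$, where the commutator subgroup of a Levi subgroup of $P$ acts trivially on $Z$, and $Z$ is a smooth toric variety under a quotient of a split maximal torus of $B$. The $G$-orbits of $X$ correspond to the torus orbits of $Z$, and the closed ones are isomorphic to $G/P_-$ with $P_-$ opposite to $P$. In particular the $G$-stable divisors have strict normal crossings, and their non-empty intersections are orbit closures.

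Since $X$ is split, the kernel of the action of the maximal torus on $Z$ is a subtorus. We fix a complementary subtorus $A$, with character group $M$ and dimension $n$. The choice of a rational point identifies $X_0$ with the group $N\rtimes A$. Let $a\colon X_0\to A$ be the projection, and define cocharacters $v_j$ of $A$ by
\[
\dv(a^m)=\sum_{j\in\mathscr D}\langle m,v_j\rangle D_j\qquad(m\in M).
\]
Let $\omega$ be the product of an invariant volume form of $N$ and of the standard invariant volume form of $A$. Then
\[
\dv\omega=-\sum_{j\in\mathscr D}m_jD_j,\qquad m_j\geq1,
\]
because $\omega^{-1}$ is a wedge product of vector fields tangent to all the $D_j$. The local structure theorem gives $m_j=1$ if $D_j$ is $G$-stable.

We fix a union $D=\bigcup_{i\in I}D_i$ of $G$-stable divisors, and set
\[
U=X\smallsetminus D,\qquad J=\mathscr D\smallsetminus I,\qquad L=\mathcal O(-K_X-D).
\]
Throughout we assume that $\mathcal O(U)^\times=\Q^\times$. Equivalently, the $v_j$ with $j\in J$ span $M^\vee_\R$. We have $\Pic U=\Z^J/M$.

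\subsection{Faces}
A {\em face} is a subset $F\subseteq I$ such that $D_F=\bigcap_{i\in F}D_i$ is not empty. We set $U_F=X\smallsetminus\bigcup_{i\in I\smallsetminus F}D_i$. The first of the following notions is taken from \cite{Wi24}, and the second is the parabolic induction of \cite[\S3.4]{Lu01}.

\begin{definition}\label{def:faces}
\begin{enumerate}
\item A face $F$ is {\em unobstructed} if $\mathcal O(U_F)=\Q$.
\item A face $F$ is {\em induced} if $D_F\cong G\times^QZ_F$ over $\Q$, where $Q$ is a parabolic subgroup containing no simple factor of $G$, and the radical of $Q\cap(G,G)$ acts trivially on $Z_F$.
\end{enumerate}
\end{definition}

The $B$-eigenvectors of the $G$-module $\mathcal O(U_F)$ are the multiples of the functions $a^m$ with $\langle m,v_j\rangle\geq0$ for all $j\in J\cup F$. Hence $F$ is unobstructed if and only if the $v_j$ with $j\in J\cup F$ satisfy a linear relation whose coefficients are all positive. A face containing an unobstructed face is unobstructed.

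Let $F$ be unobstructed. The map
\[
\Lambda\colon\R^{J\cup F}\to M^\vee_\R\times\R,\qquad \Lambda(r)=\Big(-\sum_{j\in J\cup F}r_jv_j,\ \sum_{j\in J}m_jr_j\Big)
\]
is surjective, and the polyhedron $\Pi_F=\{r\geq0\;|\;\Lambda(r)=(0,1)\}$ meets the open orthant. It is compact, since the $v_i$ with $i\in F$ are linearly independent. We set
\[
b_F=\dim\Pi_F+1=\rank\Pic U+|F|,\qquad \alpha_F=\vol\Pi_F>0.
\]
The volume is taken for the quotient of the Lebesgue measures of the source and the target of $\Lambda$, where $M^\vee$ has covolume $1$.

\subsection{Heights and measures}\label{s:measures}
We fix a smooth adelic metric on $L$, and denote by $H$ the corresponding height. The section $s$ of $L$ that restricts to $\omega^{-1}$ on $U$ has divisor $\sum_{j\in J}m_jD_j$. We extend the height to $X_0(\Ad)$ by $H(y)=\prod_v\|s(y_v)\|_v^{-1}$.

The measure $\tau_v=\|s\|_v|\omega|_v$ has a positive continuous density on $U(\Q_v)$. If $\U$ is a separated model of $U$ of finite type over $\Z$, the Lang--Weil estimates give
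\[
\tau_p(\U(\Z_p))=(1-1/p)^n+|J|/p+O(p^{-3/2}).
\]
So $\tau_\fin=\prod_p(1-1/p)^{|J|-n}\tau_p$ is a measure on $U(\Ad_\fin)$.

Let $F$ be a maximal face. Near a point of $D_F(\R)$ choose coordinates $(z,z')$, where $z=(z_i)_{i\in F}$ and $z_i$ is an equation of $D_i$. Then $\tau_\infty=g(z,z')\prod_i|dz_i/z_i|\,dz'$ with $g$ continuous. The {\em residue measure} of \cite{CT10} on $D_F(\R)$ is
\[
\tau_F=2^{|F|}g(0,z')\,dz'.
\]

Let $\mathscr B_F$ be the group of the characters $\chi$ of $A(\Ad)/A(\Q)$ such that $\chi\circ v_j=1$ for all $j\in J$ and $\chi_\infty\circ v_i=1$ for all $i\in F$. It is killed by the index of $\sum_{j\in J}\Z v_j$ in $M^\vee$, which is the order of the torsion subgroup of $\Pic U$. In particular only finitely many of its elements are unramified outside a given finite set of primes. For $\chi\in\mathscr B_F$ the function $\chi\circ a$ extends continuously to
\[
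Y_F=U_F(\R)\times U(\Ad_\fin).
\]
These functions play the role of the Brauer classes of \cite{San23}.

A {\em test function} on $Y_F$ is a product $f=\prod_vf_v$, where $f_\infty$ is continuous, $f_p$ is locally constant, all of them have compact support, and $f_p$ is the characteristic function of $\U(\Z_p)$ for almost all $p$. We set
\begin{equation}\label{eq:muF}
\mu_F(f)=\sum_{\chi\in\mathscr B_F}\int_{D_F(\R)\times U(\Ad_\fin)}f\cdot(\chi\circ a)\,d\tau_F\,d\tau_\fin.
\end{equation}
Some open subgroup $K\subseteq A(\widehat\Z)$ preserves $f$ and the metrics. Only the finite group of characters trivial on $K$ contributes to the sum. By orthogonality, $\mu_F$ is a positive measure.

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $X$ and $D$ be as in Section~\ref{s:notations}, and let $\U$ be a separated model of $U$ of finite type over $\Z$. Let $\mathscr F$ be the set of the unobstructed faces of largest cardinality. Assume that $\mathscr F$ is not empty and that its elements are induced. Then for every sufficiently small dense open subset $W$ of $X^\circ$ we have
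\[
\#\{x\in\U(\Z)\cap W(\Q)\;|\;H(x)\leq T\}=(c+o(1))\,T(\log T)^{b-1}
\]
as $T\to\infty$, where $b=b_F$ for $F\in\mathscr F$ and
\[
c=\sum_{F\in\mathscr F}\alpha_F\,\mu_F\big(D_F(\R)\times\U(\widehat\Z)\big).
\]
\end{theorem}

If $\Pic U$ is torsion-free then $\mu_F=\tau_F\otimes\tau_\fin$, so that $c>0$ as soon as $\U(\widehat\Z)\neq\varnothing$.

\begin{theorem}\label{thm:homogeneous}
Suppose that $U$ is the homogeneous space $X^\circ$. Then the assumptions on $\mathscr F$ in Theorem~\ref{thm:main} always hold, and $b$ is the number of colors of $U$.
\end{theorem}

For example, let $U$ be the variety of idempotent matrices of size $k+l$ and rank $k$, with $1\leq k\leq l$. It has $k+1$ colors and Picard group $\Z$, and the Borel stabilizers are connected, being images of unit groups of algebras. The number of integral points in $W$ is therefore asymptotic to $cT(\log T)^k$ with $c>0$. For $k=l=1$ this is the order of growth found in \cite{OS14}.

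\section{Reduction to a single face}\label{s:reduction}

\subsection{The local statement}
Let $F$ be an unobstructed maximal face. For $R>0$ consider the following measures on $Y_F\times\R$, where $t$ is the coordinate of $\R$:
\[
\nu_R=e^{-R}R^{1-b_F}\sum_{x\in X^\circ(\Q)}\delta_{(x,\,\log H(x)-R)},\qquad \mu=\alpha_F\,\mu_F\otimes e^tdt.
\]

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item The number of points $x\in X^\circ(\Q)$ with $H(x)\leq T$ in a given compact subset of $Y_F$ is $O(T(\log T)^{b_F-1})$ for $T\geq2$.
\item If $F$ is induced, then $\nu_R$ converges vaguely to $\mu$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

Part (1) is proved in Section~\ref{s:unfolding} and part (2) in Section~\ref{s:end}.

\subsection{Proof of Theorem~\ref{thm:main}}
The open sets $U_F(\R)$, with $F$ maximal, cover $X(\R)$. Let $(\psi_F)$ be a subordinate partition of unity. If $F'\neq F$ is maximal then $U_{F'}$ does not meet $D_F$, so $\psi_F=1$ on $D_F(\R)$. We count the integral points with each weight $\psi_F$ separately.

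If $F$ is obstructed, take a non-constant regular function on $U_F$. It is bounded on $\supp\psi_F$ and has bounded denominators on $\U(\Z)$. So the integral points in $\supp\psi_F$ lie in finitely many of its fibers, and we require $W$ to avoid these.

If $F$ is unobstructed and not in $\mathscr F$, then $b_F<b$, and its contribution is negligible by Theorem~\ref{thm:local}(1).

Finally let $F\in\mathscr F$. Such a face is maximal. Fix a prime $p$ and restrict $\mu_F$ to $U_F(\R)\times\U(\widehat\Z)$. Its image in $U(\Q_p)$ is given by finitely many terms of (\ref{eq:muF}), hence is absolutely continuous with respect to $\tau_p$. So the closed set where $y_p\notin W(\Q_p)$ is $\mu$-null, and the points outside $W$ do not contribute to the limit. By Theorem~\ref{thm:local}(2), for fixed $C>0$ the points with $e^{-C}T<H(x)\leq T$ contribute
\[
\Big((1-e^{-C})\,\alpha_F\,\mu_F\big(D_F(\R)\times\U(\widehat\Z)\big)+o(1)\Big)\,T(\log T)^{b-1}.
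\]
By Theorem~\ref{thm:local}(1) the points of smaller height contribute $O(e^{-C}T(\log T)^{b-1})$. We conclude by letting $C\to\infty$. \qed

\subsection{Proof of Theorem~\ref{thm:homogeneous}}
Here $J$ is the set of colors, and the maximal faces correspond to the closed orbits. So $|F|=n$ for each of them, and $b_F=|J|$ if $F$ is unobstructed.

A simple factor of $G$ contained in $P_-$ lies in the commutator subgroup of its Levi subgroup and commutes with $N$. It would act trivially on $N\times Z$, which is excluded. Hence all maximal faces are induced, with $Q=P_-$ and $Z_F$ a point.

It remains to find an unobstructed face. The cones spanned by $\{v_i\}_{i\in F}$, with $F$ maximal, cover the valuation cone $\mathcal V$, which is convex of dimension $n$ \cite[\S\S21, 29]{Ti11}. The cone $\mathcal C$ spanned by $\{v_j\}_{j\in J}$ also has dimension $n$. If the interiors of $\mathcal V$ and $-\mathcal C$ were disjoint, some $m\in M\smallsetminus\{0\}$ would be non-negative on $\mathcal V\cup\mathcal C$, and $a^m$ would be a non-constant regular function on $X$. Therefore the interior of $-\mathcal C$ meets the interior of the cone of some maximal face $F$. This gives a positive relation among the $v_j$ with $j\in J\cup F$. \qed

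\section{Unipotent averages}\label{s:averages}

In the rest of the paper $F$ is an unobstructed maximal face, $Y=Y_F$ and $b=b_F$.

\subsection{Measures on an orthant}
Let $E=M^\vee_\R\times\R$ and $w=(0,1)\in E$. We denote by $(r,\beta)$ the points of $\R^d\times E$.

\begin{definition}
A complex Radon measure $\sigma$ on $\R^d_{\geq0}\times E$ is {\em regular with mean $c$} if:
\begin{enumerate}
\item for each $q$, the integrals of $(1+|\beta|)^q$ against $|\sigma|$ over the sets $(r+[0,1]^d)\times E$ are bounded independently of $r$;
\item as $\min_ir_i\to\infty$, the translates of $\sigma$ by $(-r,0)$ converge vaguely to $dr\otimes\eta$, where $\eta$ is a measure on $E$ of total mass $c$.
\end{enumerate}
For $d=0$ this means that $\sigma$ has finite moments of all orders and total mass $c$.
\end{definition}

Given two regular measures, the image of their product under the map $(r,\beta,r',\beta')\mapsto(r,r',\beta+\beta')$ is regular, and its mean is the product of the means. Indeed condition (1) is clear, and it allows us to truncate $\beta$ and $\beta'$ when checking condition (2).

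\begin{lemma}\label{lemma:orthant}
Let $\sigma$ be regular with mean $c$ on $\R^{J\cup F}_{\geq0}\times E$, and let $\Psi\in C_c(E)$. Then the following integral converges absolutely for every $R\in\R$, and as $R\to\infty$
\[
\int\Psi(\Lambda r+\beta-Rw)\,d\sigma=\Big(c\,\alpha_F\int_E\Psi+o(1)\Big)R^{b-1}.
\]
\end{lemma}

\begin{proof}
The kernel of $\Lambda$ has dimension $b-1$ and meets the orthant only in $0$. So for $C\geq1$ the set $\{r\geq0\;|\;|\Lambda r-Rw|\leq C\}$ meets $O(C^{n+1}(|R|+C)^{b-1})$ unit cubes. We cut $E$ into dyadic shells and apply condition (1) with $q$ large. This proves absolute convergence, and shows that for $R\geq1$ the region $|\beta|\geq C$ contributes $O(C^{-1}R^{b-1})$.

We may therefore insert a continuous cutoff in $\beta$. Then $O(R^{b-1})$ cubes contribute, each by $O(1)$. As $\Pi_F$ meets the open orthant, its intersections with the coordinate hyperplanes are proper faces. So for any fixed $C'$ only $o(R^{b-1})$ of these cubes contain a point with $\min_ir_i\leq C'$.

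Now take a continuous partition of unity on $\R^{J\cup F}$ formed by the integral translates of one function of compact support. The pieces of the integrand, translated back to the origin, form a bounded equicontinuous family with supports in a fixed compact set. By condition (2) we may replace $\sigma$ with $dr\otimes\eta$, with total error $o(R^{b-1})$. Finally
\[
R^{1-b}\int_{r\geq0}\Psi(\Lambda r+\beta-Rw)\,dr\longrightarrow\alpha_F\int_E\Psi
\]
uniformly for bounded $\beta$, as one sees by integrating along the fibers of $\Lambda$.
\end{proof}

\subsection{The Euler product}
We have $A(\Ad)=A(\Q)\times A(\R)^\circ\times A(\widehat\Z)$, and the logarithm of the idelic norm $\log|\cdot|\colon A(\Ad)\to M^\vee_\R$ is the projection onto $A(\R)^\circ\cong M^\vee_\R$. On $X_0(\Ad)$ we consider the measure
\[
\tau=\tau_\infty\prod_p(1-1/p)^{-n}\tau_p.
\]
Then $H\tau$ is the product of the Haar measure of $N(\Ad)$ for which $N(\Q)$ has covolume $1$, the counting measure of $A(\Q)$, the Lebesgue measure of $M^\vee_\R$ and the Haar probability measure of $A(\widehat\Z)$.

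\begin{proposition}\label{prop:euler}
Let $f$ be a test function, $\chi$ a character of finite order of $A(\Ad)/A(\Q)$, and $\Psi\in C_c(E)$. The integral
\[
\mathcal I(R)=\int_{X_0(\Ad)}f(y)\,\chi(a(y))\,\Psi\big(\log|a(y)|,\ \log H(y)-R\big)\,d\tau(y)
\]
converges absolutely for every $R$. As $R\to\infty$, the quantity $R^{1-b}\mathcal I(R)$ tends to $0$ if $\chi\notin\mathscr B_F$, and otherwise to
\[
\alpha_F\int_E\Psi\cdot\int f\cdot(\chi\circ a)\,d\tau_F\,d\tau_\fin.
\]
\end{proposition}

\begin{proof}
Choose smooth adelic metrics on the bundles $\mathcal O(D_j)$ such that the canonical sections $s_j$ have norm at most $1$. Let $S$ be a finite set of places, containing $\infty$, outside which all our data have good reduction, the metrics come from the models, $\chi$ is unramified and $f_p$ is the characteristic function of $\U(\Z_p)$. On the support of $f$ set
\[
r_j=-\sum_{p\notin S}\log\|s_j(y_p)\|_p\quad(j\in J),\qquad r_i=-\log\|s_i(y_\infty)\|_\infty\quad(i\in F).
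\]
The formulas for the divisors of $a^m$ and $s$ give
\[
\big(\log|a(y)|,\log H(y)\big)=\Lambda r+\sum_{v\in S}\beta_v(y_v).
\]
Here $\beta_v$ is a linear combination of the functions $\log\|s_j\|_v$ with $j\in J$, plus a function that is continuous on $U_F(\R)$ if $v=\infty$ and on $U(\Q_v)$ otherwise. We will write the distribution of the right hand side in terms of regular measures.

{\em The primes of $S$.} The image under $\beta_p$ of $(1-1/p)^{-n}f_p\cdot(\chi_p\circ a)\,\tau_p$ has finite moments of all orders, because all powers of $\log\|s_j\|_p$ are locally integrable.

{\em The real place.} We claim that the image of $f_\infty\cdot(\chi_\infty\circ a)\,\tau_\infty$ under $((r_i)_{i\in F},\beta_\infty)$ is regular. We also claim that its mean is $\int f_\infty\cdot(\chi_\infty\circ a)\,d\tau_F$ if $\chi_\infty\circ v_i=1$ for all $i\in F$, and $0$ otherwise.

We may assume that $f_\infty$ is supported in a small chart with coordinates $(z,z')$, where $z=(z_i)_{i\in F'}$ are equations of the components of $D$ through the center, and $F'\subseteq F$. A unit cube in the variables $r_i$ confines each $\log|z_i|$ to an interval of bounded length. For $j\in J$ the divisor $D_j$ does not contain $D_{F'}$. By the Weierstrass preparation theorem, a local equation of $D_j$ is then a unit times a monic polynomial in a suitable linear coordinate among the $z'$. Hence $\int|\log\|s_j(z,z')\||^q\,dz'$ is bounded independently of $z$, which gives condition (1).

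If $F'\neq F$ then some $r_i$ is bounded on the support of $f_\infty$, so the mean is $0$, and $f_\infty$ vanishes on $D_F(\R)$. If $F'=F$ write $a=a'\prod_iv_i(z_i)$, where $a'$ is defined at the generic point of $D_F$. Substitute $z_i=\epsilon_ie^{-u_i}$ with $\epsilon_i=\pm1$. As $z\to0$, the functions $r_i-u_i$, $\beta_\infty$ and $\chi_\infty\circ a'$ converge for almost all $z'$. By dominated convergence condition (2) holds, with mean
\[
\sum_\epsilon\prod_{i\in F}\chi_\infty(v_i(\epsilon_i))\int\big(f_\infty\cdot(\chi_\infty\circ a')\cdot g\big)(0,z')\,dz'.
\]
This proves both claims.

{\em The primes outside $S$.} For $y\in\U(\Z_p)\cap X_0(\Q_p)$ let $e(y)=(\ord_ps_j(y))_{j\in J}$. Then $a(y)\in A(\Z_p)\prod_jv_j(p)^{e_j(y)}$. So $\chi_p(a(y))=\prod_j\chi_j(p)^{e_j(y)}$, where $\chi_j$ is a Dirichlet character, which is principal if and only if $\chi\circ v_j=1$. Consider the power series in the variables $x=(x_j)_{j\in J}$
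\[
\Phi_p(x)=(1-1/p)^{-n}\int_{\U(\Z_p)}\chi_p(a(y))\,x^{e(y)}\,d\tau_p(y).
\]
We regard $x^e$ as the Dirac measure at $e\log p\in\R^J$. The distribution of $(r_j)_{j\in J}$ is then the convolution of the $\Phi_p$ for $p\notin S$.

Fix $q$ and use the submultiplicative norm $\|\sum c_ex^e\|=\sum|c_e|(1+|e|\log p)^q$, where $|e|=\sum_je_j$. The constant term of $\Phi_p$ is $1$. By the Lang--Weil estimates the coefficient of $x_j$ is $\chi_j(p)/p+O(p^{-3/2})$.

The set where $|e(y)|\geq2$ has measure $O(p^{-2})$. Indeed such a point either reduces to the singular locus of $\bigcup_jD_j$, or reduces to a smooth point and meets the divisor modulo $p^2$. Moreover $\int_{\U(\Z_p)}|e|^{4q}d\tau_p$ is bounded independently of $p$. To see this, pull back to an embedded resolution of $\bigcup_jD_j$, which we may assume to have good reduction outside $S$: there the $s_j$ are locally monomial and the Jacobian is integral. By H\"older's inequality the terms of degree at least $2$ of $\Phi_p$ have norm $O(p^{-3/2}(\log p)^q)$. Therefore
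\[
\varepsilon_p=\Phi_p(x)\prod_{j\in J}\Big(1-\frac{\chi_j(p)x_j}p\Big)\quad\text{satisfies}\quad\|\varepsilon_p-1\|=O(p^{-3/2}(\log p)^q).
\]
So the convolution $\varepsilon$ of the $\varepsilon_p$ has finite moments of all orders. The distribution of $(r_j)_{j\in J}$ is $\varepsilon*\bigotimes_{j\in J}\sigma_j$, where
\[
\sigma_j=\sum_{k\text{ prime to }S}\frac{\chi_j(k)}k\,\delta_{\log k}.
\]
By the periodicity of $\chi_j$, the measure $\sigma_j\otimes\delta_0$ is regular. Its mean is $\prod_{p\in S}(1-1/p)$ if $\chi_j$ is principal, and $0$ otherwise. If all $\chi_j$ are principal, then $\varepsilon$ has total mass $\prod_{p\notin S}(1-1/p)^{|J|-n}\tau_p(\U(\Z_p))$.

We now take the product of the measures attached to the places of $S$, of the $\sigma_j\otimes\delta_0$, and of the measure $\Lambda_*\varepsilon$ on $E$. It is regular, and $\mathcal I(R)$ is the integral of Lemma~\ref{lemma:orthant} for this product. The lemma gives the limit. Applied to $|f|$, $|\Psi|$ and $\chi=1$, it also gives the absolute convergence.
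\end{proof}

\subsection{Unfolding}\label{s:unfolding}
The bundle $L$ is naturally $G$-linearized. We let $G(\Ad)$ act on $Y\times\R$ by
\[
g(y,t)=\Big(gy,\ t+\sum_v\log\frac{\|l_v\|_v}{\|g_vl_v\|_v}\Big),\qquad l_v\in L_{y_v}\smallsetminus\{0\}.
\]
This action is continuous and commutes with the translations of $t$. An element $\gamma\in G(\Q)$ sends $(x,\log H(x))$ to $(\gamma x,\log H(\gamma x))$, so $\nu_R$ is $G(\Q)$-invariant.

Let $\nu_R^0$ be the part of $\nu_R$ given by the points of $X_0(\Q)$; it is $N(\Q)$-invariant. For an $N(\Q)$-invariant Radon measure $\nu$ on $Y\times\R$ we set
\[
\overline\nu=\int_{N(\Ad)/N(\Q)}u_*\nu\,du.
\]

\begin{proposition}\label{prop:average}
The measures $\nu^0_R$ are finite on compact sets, uniformly as $R\to\infty$. Every vague limit $\nu^0$ of them satisfies $\overline{\nu^0}=\mu$.
\end{proposition}

\begin{proof}
For $h\in A(\Ad)$ let $d(h)$ be the logarithm of the modulus of conjugation by $h$ on $N(\Ad)$. It is a linear function of $\log|h|$. The section $s$ is $N$-invariant, and $A$ acts on it by the determinant of its action on $\Lie N$. So for $y\in X_0(\Ad)$ and $u\in N(\Ad)$ we have
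\[
hu\,(y,\log H(y))=(huy,\ \log H(huy)-d(h)).
\]

Let $f$ be a test function and $\varphi\in C_c(\R)$, both non-negative. Since $X_0(\Q)=N(\Q)A(\Q)$, unfolding the sum over $N(\Q)$ gives
\[
\big(h_*\overline{\nu^0_R}\big)(f\otimes\varphi)=\frac{e^{-R-d(h)}}{R^{b-1}}\sum_{\gamma\in A(\Q)}\int_{N(\Ad)}f(uh\gamma)\,\varphi\big(\log H(uh\gamma)-R-d(h)\big)\,du.
\]
Let $K\subseteq A(\widehat\Z)$ be an open subgroup preserving $f$ and the metrics. Let $\kappa\geq0$ be a continuous function of compact support and integral $1$ on $A(\R)^\circ\cong M^\vee_\R$. We integrate over $h\in A(\R)^\circ\times K$, against $\kappa$ and the Haar probability measure of $K$. The characteristic function of $A(\Q)A(\R)^\circ K$, divided by the volume of $K$, is the sum of the finitely many characters $\chi$ trivial on this subgroup. By the description of $H\tau$ we obtain
\[
\int\kappa(\xi)\,\big(\xi_*\overline{\nu^0_R}\big)(f\otimes\varphi)\,d\xi=R^{1-b}\sum_\chi\mathcal I_\chi(R),
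\]
where $\mathcal I_\chi$ is the integral of Proposition~\ref{prop:euler} for
\[
\Psi(\xi,t)=\kappa(\xi)\,e^{t-d(\xi)}\varphi(t-d(\xi)).
\]
As $\int_E\Psi=\int e^t\varphi(t)\,dt$, that proposition and (\ref{eq:muF}) give
\begin{equation}\label{eq:smoothed}
\lim_{R\to\infty}\int\kappa(\xi)\,\big(\xi_*\overline{\nu^0_R}\big)(f\otimes\varphi)\,d\xi=\mu(f\otimes\varphi).
\end{equation}

Let $\Omega$ be a relatively compact fundamental domain for $N(\Ad)/N(\Q)$, and let $\mathcal K\subset Y\times\R$ be compact. Choose $f$ and $\varphi$ with $f\otimes\varphi\geq1$ on $(\supp\kappa)\,\Omega\,\mathcal K$. Then $\nu_R^0(\mathcal K)$ is at most the integral in (\ref{eq:smoothed}). This proves the first assertion.

By dominated convergence, a vague limit $\nu^0$ satisfies
\[
\int\kappa(\xi)\,\big(\xi_*\overline{\nu^0}\big)(f\otimes\varphi)\,d\xi=\mu(f\otimes\varphi)
\]
for all $\kappa$. We conclude by letting $\kappa$ tend to the Dirac measure at the identity.
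\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(1)]
The above argument, without the factor $R^{1-b}$, applies to every $R\in\R$. So the points of $X_0(\Q)$ in a compact subset of $Y$ with $|\log H(x)-R|\leq1$ are finite in number, and their number is $O(e^RR^{b-1})$ for large $R$. The height is bounded below on $X_0(\Q)$, because $s$ does not vanish there. Summing over $R$ gives the estimate for $X_0$.

As $G(\Q)$ is Zariski dense, finitely many translates $\gamma X_0$ with $\gamma\in G(\Q)$ cover $X^\circ$. Each $\gamma$ changes the height by a bounded factor, and the estimate for $X^\circ$ follows.
\end{proof}

\section{Limit measures}\label{s:limits}

\subsection{The set of limits}
Let $\Lim$ be the set of all vague limits of $\nu_R$ along sequences $R\to\infty$. By Theorem~\ref{thm:local}(1) it is non-empty and compact, and it suffices to show that $\Lim=\{\mu\}$. Its elements are $G(\Q)$-invariant.

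For $k\in\R$ define an operator $\theta_k$ on measures by
\[
(\theta_k\nu)(f)=e^{-k}\int f(y,t-k)\,d\nu(y,t).
\]
We have $\theta_k\nu_R=(1+k/R)^{b-1}\nu_{R+k}$, so $\theta_k\Lim=\Lim$.

\begin{lemma}\label{lemma:support}
Let $\nu\in\Lim$, and let $\nu^0$ be its restriction to the open set $y_\infty\notin\Delta$. Then $\overline{\nu^0}=\mu$. Moreover $\nu$ is concentrated on the set $y_\infty\in D_F$.
\end{lemma}

\begin{proof}
Let $\nu$ be the limit of $\nu_R$ along a sequence. After passing to a subsequence, $\nu^0_R$ has a limit $\nu'\leq\nu$, and $\overline{\nu'}=\mu$ by Proposition~\ref{prop:average}. In particular $\nu'$ and $\mu$ agree on $N(\Ad)$-stable Borel sets. So $\nu'$ gives no mass to the set $y_\infty\in\Delta$, nor to the set $y_\infty\notin D_F$.

On the other hand $\nu-\nu'$ is supported on the closed set $y_\infty\in\Delta$, because $X^\circ\smallsetminus X_0\subseteq\Delta$. Hence $\nu'=\nu^0$. The last assertion follows from the $G(\Q)$-invariance of $\nu$, since the translates of $X\smallsetminus\Delta$ under $G(\Q)$ cover the toroidal variety $X$.
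\end{proof}

Let $G'$ be the simply connected cover of $(G,G)$. We regard $N$ as a subgroup of $G'$.

\begin{lemma}\label{lemma:invariant}
If $\nu\in\Lim$ is $G'(\R)$-invariant then $\nu=\mu$.
\end{lemma}

\begin{proof}
The set $\Delta$ is stable under the center of $G$, so it contains no $G'$-orbit. For every $z\in X(\R)$ the set of the $g\in G'(\R)$ with $gz\in\Delta$ is thus Haar null. By Fubini's theorem $\nu=\nu^0$.

Moreover $\nu$ is invariant under $N(\R)N(\Q)$, which is dense in $N(\Ad)$. Therefore $\nu=\overline\nu=\overline{\nu^0}=\mu$.
\end{proof}

If $G$ is a torus this already proves Theorem~\ref{thm:local}(2). We assume from now on that $G'$ is not trivial.

\subsection{Induced faces}
Let $F$ be induced, with $Q$ and $Z_F$ as in Definition~\ref{def:faces}. Let $Q'$ be the preimage of $Q$ in $G'$, and let $V$ be the group of real points of its unipotent radical. In the center of a Levi subgroup of $Q'(\R)$ we choose an $\R$-diagonalizable one-parameter subgroup $(g_k)_{k\in\R}$ whose weights on $\Lie V$ are all positive. We normalize it so that $g_k$ has determinant $e^k$ on $\Lie V$. It is unbounded in every simple factor of $G'(\R)$, because $Q$ contains no simple factor.

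The group $Q'(\R)$ acts on $\widehat Z=Z_F(\R)\times\R$. Since $F$ is maximal, the Poincar\'e residue identifies $L|_{D_F}$ equivariantly with the anticanonical bundle of $D_F$. The radical of $Q'$ fixes $Z_F$ pointwise, so it acts on the fibers of $L$ over $Z_F$ by its determinant on $\Lie G'/\Lie Q'$. Hence
\begin{equation}\label{eq:radical}
v(z,t)=(z,t),\qquad g_k(z,t)=(z,t+k)\qquad\text{for }v\in V,\ (z,t)\in\widehat Z.
\end{equation}

Fix a non-negative locally constant function $f_\fin$ of compact support on $U(\Ad_\fin)$. Choose a compact open subgroup of $G'(\Ad_\fin)$ preserving $f_\fin$ and the metrics, and let $\Gamma$ be its intersection with $G'(\Q)$. This is a lattice in the connected semisimple Lie group $G'(\R)$. By Lemma~\ref{lemma:support}, integrating $f_\fin$ against $\nu\in\Lim$ gives a $\Gamma$-invariant Radon measure $\nu_\infty$ on
\[
D_F(\R)\times\R=G'(\R)\times^{Q'(\R)}\widehat Z.
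\]
Fix also a non-negative $h\in C_c(\widehat Z)$, and let $dq$ be a left Haar measure of $Q'(\R)$. The formula
\[
\phi\longmapsto\int\!\!\int_{Q'(\R)}\phi(gq)\,h(q^{-1}\zeta)\,dq\;d\nu_\infty([g,\zeta]),\qquad\phi\in C_c(G'(\R)),
\]
defines a left $\Gamma$-invariant Radon measure on $G'(\R)$. We denote by $[\nu]$ the corresponding measure on $\Gamma\backslash G'(\R)$. It depends on the pair $(f_\fin,h)$.

\begin{lemma}\label{lemma:duality}
\begin{enumerate}
\item The map $\nu\mapsto[\nu]$ is continuous for the vague topologies.
\item If $[\nu]$ is $G'(\R)$-invariant for all pairs $(f_\fin,h)$, then so is $\nu$.
\item The measure $[\nu]$ is right $V$-invariant, and $[\theta_k\nu]$ is its image under right multiplication by $g_{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $G'(\R)\times\widehat Z\to D_F(\R)\times\R$ is a principal $Q'(\R)$-bundle. Integration along its fibers is a continuous $G'(\R)$-equivariant surjection between the spaces of continuous functions of compact support. The products $\phi\otimes h$ span a dense subspace of its source. This gives (1) and (2).

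The measure $dq$ is right $V$-invariant, so by (\ref{eq:radical}) the same is true of $[\nu]$. Since $g_k$ has determinant $e^k$ on $\Lie Q'$, we have $\int\Phi(qg_k)\,dq=e^k\int\Phi(q)\,dq$ for every $\Phi\in C_c(Q'(\R))$. By (\ref{eq:radical}), replacing $\nu$ with $\theta_k\nu$ amounts to replacing the inner integral with
\[
e^{-k}\int\phi(gq)\,h\big((qg_k)^{-1}\zeta\big)\,dq=\int\phi(gqg_{-k})\,h(q^{-1}\zeta)\,dq.
\]
This proves (3).
\end{proof}

\subsection{End of the proof}\label{s:end}
Let $\lambda$ be the invariant probability measure on $\Gamma\backslash G'(\R)$. By the Howe--Moore theorem the flow $(g_k)$ is mixing. We use the following standard consequence, the equidistribution of expanding horospheres.

\begin{proposition}[{\cite[Proposition 2.2.1]{KM96}}]\label{prop:horospheres}
Let $\psi\in C_c(V)$ be non-negative with integral $1$, and let $\phi\in C_c(\Gamma\backslash G'(\R))$. As $k\to+\infty$, the functions
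\[
\phi_k(x)=\int_V\psi(v)\,\phi(xvg_{-k})\,dv
\]
converge to the constant $\lambda(\phi)$, uniformly on compact sets.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:local}(2)]
By Lemma~\ref{lemma:duality}(3), for all $\nu\in\Lim$ and all $k$ we have
\begin{equation}\label{eq:flow}
[\theta_k\nu](\phi)=[\nu](\phi_k).
\end{equation}

We first determine the total mass $|\nu|$ of $[\nu]$. Take $\phi\geq0$ with $\lambda(\phi)>0$. The left hand side of (\ref{eq:flow}) is bounded in $k$, because $\Lim$ is compact. By Fatou's lemma $|\nu|$ is finite. Dominated convergence in (\ref{eq:flow}) then shows that $[\theta_k\nu]\to|\nu|\lambda$ as $k\to+\infty$.

Let $\nu'\in\Lim$ be a limit point of $\theta_k\nu$ as $k\to+\infty$. Then $[\nu']=|\nu|\lambda$, for every pair $(f_\fin,h)$. By Lemmas~\ref{lemma:duality}(2) and~\ref{lemma:invariant} we get $\nu'=\mu$. Thus $\mu\in\Lim$, and $|\nu|=|\mu|$ for all $\nu\in\Lim$.

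Next we show that the measures $[\nu]$, with $\nu\in\Lim$, are uniformly tight. Choose non-negative continuous functions $\rho_l$ of compact support on $\Gamma\backslash G'(\R)$ that increase to $1$. The continuous functions $\nu\mapsto[\nu](\rho_l)$ on the compact space $\Lim$ increase to the constant $|\mu|$. By Dini's theorem they converge uniformly, which is the required tightness.

Finally let $\nu\in\Lim$ and apply (\ref{eq:flow}) to $\theta_{-k}\nu$. We get
\[
[\nu](\phi)=[\theta_{-k}\nu](\phi_k).
\]
The functions $\phi_k$ are uniformly bounded. By tightness and Proposition~\ref{prop:horospheres}, the right hand side tends to $|\mu|\lambda(\phi)$ as $k\to+\infty$. So $[\nu]=|\mu|\lambda$ for every pair $(f_\fin,h)$. Lemmas~\ref{lemma:duality}(2) and~\ref{lemma:invariant} give $\nu=\mu$.
\end{proof}

\end{document}
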